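\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setenumerate[1]{label=\textbf{\arabic*.},ref=\arabic*}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hb}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\renewcommand{\O}{\Omega}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\mc}{\mathcal}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
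\newtheorem{fact}[theorem]{Fact}

\subjclass[2020]{20F65, 20F67, 22E40, 57K30, 57N16}
\title[Convex cocompact actions of cubulated groups]{On convex cocompact projective actions of cubulated relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cubulated group which is hyperbolic relative to abelian subgroups acts faithfully on a properly convex open subset of some real projective space, with compact convex core.
For virtually abelian peripheral subgroups, the same holds as soon as each of them acts properly and cocompactly on a simplex, a condition which is known to be necessary.
In particular the fundamental group of every orientable cusped hyperbolic $3$-manifold is convex cocompact.
Together with an obstruction due to Islam and Zimmer, the theorem also determines which closed aspherical $3$-manifolds have a virtually convex cocompact fundamental group.
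\end{abstract}

\maketitle

\section{Introduction}

Consider a properly convex open subset $\O$ of $\R\PP^d$, that is, a bounded convex open subset of an affine chart, and a discrete group $\G\subset\PGL_{d+1}(\R)$ preserving it.
The group acts by isometries of the Hilbert metric, so $\O/\G$ is an orbifold.
The accumulation points in $\partial\O$ of all the $\G$-orbits of $\O$ form the \emph{full orbital limit set}.
The quotient by $\G$ of its convex hull in $\O$ is the \emph{convex core} of $\O/\G$.
Following Danciger--Gu\'eritaud--Kassel \cite{DGK}, the action is \emph{convex cocompact} if the convex core is nonempty and compact.
We call an abstract group convex cocompact if it has a faithful action of this kind, in some dimension.

The theory of geometrical finiteness \cite{CM,CLT} describes convex cores which fail to be compact only because of cusps.
It was developed mostly for round domains, those whose boundary is strictly convex and $\mc C^1$, and even there cusps are delicate.
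Blayac and Marquis \cite{BM} showed that a nonuniform lattice of $\SL_2(\R)$, acting irreducibly on $\R\PP^4$, has a convex core of finite volume in some invariant round domains and of infinite volume in others.
Here we keep the group fixed, let the representation vary as well as the domain, and ask whether the cusps can be removed altogether.

For a lattice of $\SL_2(\R)$ this is classical.
As soon as a cusp has rank at least two, it is impossible in a round domain, since a compact convex core then forces $\G$ to be Gromov-hyperbolic \cite{DGK}.
In a general domain, however, a subgroup $\Z^k$ may act cocompactly on a properly embedded $k$-simplex, which takes the place of the cusp.
The structure of relatively hyperbolic convex cocompact groups is well understood \cite{IZ1,Wei}, but the known examples belong to special families.
We show that they are abundant.
Recall that a group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

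\begin{theorem}\label{thm:main}
Let $\G$ be an infinite cubulated group which is hyperbolic relative to a finite family $\mc P$ of virtually abelian subgroups of rank at least two.
\begin{itemize}
\item[(a)] Suppose that each $P\in\mc P$ acts properly and cocompactly by projective transformations on an open simplex, which is the case if $P$ is abelian. Then $\G$ is convex cocompact.
\item[(b)] In all cases, a finite-index subgroup of $\G$ is convex cocompact.
\end{itemize}
\end{theorem}

The assumption on ranks is harmless, as virtually cyclic subgroups can be dropped from a peripheral structure.
The assumption in (a) is necessary: Islam and Zimmer \cite{IZ1} proved that if such a group is convex cocompact, then each $P\in\mc P$ acts cocompactly on a properly embedded simplex.
So (a) says exactly which of these groups are convex cocompact.
The assumption fails for instance for the product of two infinite dihedral groups.

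Islam and Zimmer also proved that a closed orientable aspherical $3$-manifold with convex cocompact fundamental group belongs to the list in the second point below \cite{IZ2}.
We obtain the converse up to finite covers.

\begin{corollary}\label{cor:3mfd}
Let $M$ be an orientable $3$-manifold.
\begin{enumerate}
\item If $M$ is hyperbolic, noncompact and of finite volume, then $\pi_1(M)$ is convex cocompact.
\item Suppose $M$ is closed and aspherical. Then $\pi_1(M)$ is virtually convex cocompact if and only if either $M$ is modelled on $\R^3$, $\Hb^2\times\R$ or $\Hb^3$, or $M$ is not geometric and all the pieces of its geometric decomposition are hyperbolic.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main}(b) also applies to limit groups, which are hyperbolic relative to abelian subgroups \cite{Dah} and virtually cubulated \cite{Wise}.

When $\mc P$ is empty, the conclusion of the theorem is essentially the result of Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} that cubulated hyperbolic groups have Anosov representations.
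This is the closest earlier work, and we share its starting point, which goes back to Haglund--Wise \cite{HW1} and Vinberg \cite{Vin}: attach a linear reflection to each wall of the cube complex, and multiply the reflections along paths.
This alone does not handle a peripheral subgroup $\Z^k$.
In the model case of a product of infinite dihedral groups, the extremal weights of $\Z^k$ are the $2k$ vertices of a cross-polytope, whereas a compact convex core requires the $k+1$ vertices of a simplex.

The idea is to add by hand $k+1$ much larger weights for each peripheral subgroup, and to make them interact with the reflections.
This raises two difficulties.
First, the weights attached to a flat of the cube complex cannot interact with the walls which cross that flat.
We therefore need walls which pass between two given flats and avoid both, and we add such walls to the cube complex in Section~\ref{sec:barriers}.
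Second, the new weights are characters of a peripheral subgroup, which must be extended to a finite-index subgroup of $\G$.
In general no extension vanishes on all the other peripheral subgroups: for a cusped $3$-manifold this would contradict Poincar\'e duality.
In Section~\ref{sec:slow} we find extensions which are as small as we like on them.
The representation is defined in Section~\ref{sec:rep}.
In Section~\ref{sec:estimates} we prove that its norm is coarsely multiplicative along geodesics, away from the flats, and in Section~\ref{sec:core} we deduce that the convex core is compact.

We end with the previously known convex cocompact groups which are relatively hyperbolic and contain $\Z^2$.
The first ones are Benoist's reflection groups \cite{Ben}.
Others were obtained by generalised Dehn filling \cite{CLM}, by deforming and gluing hyperbolic manifolds \cite{BDL,BV}, and by combination theorems \cite{DGK2}.
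Convex cocompact reflection groups are classified in \cite{DGKLM}.
Ballas--Danciger--Lee \cite{BDL} ask whether closed $3$-manifolds with only hyperbolic pieces carry convex projective structures, which amounts to requiring $d=3$ in Corollary~\ref{cor:3mfd}.
We do not answer that question, since our construction gives no control on $d$.

\section{Cubulated relatively hyperbolic groups}

Throughout the paper, $\G$ and $\mc P$ are as in Theorem~\ref{thm:main}.
In this section $X$ is any \emph{cubulation} of $\G$, i.e.\ a CAT(0) cube complex with a proper cocompact action of $\G$, and $D$ is its dimension.

\subsection{Walls and gates}

We recall standard material, see \cite{Sag,HW1,Wise}.
Points of $X$ are vertices, paths are edge paths, and walls are hyperplanes.
The distance $d(x,y)$ is the cardinality of the set $\W(x,y)$ of walls separating $x$ from $y$.
We write $\W(x,x'|y,y')$ for the set of walls separating $\{x,x'\}$ from $\{y,y'\}$, and $I(x,y)$ for the union of the geodesics from $x$ to $y$.
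Intervals are convex, and finitely many convex subcomplexes which meet pairwise have a common vertex (Helly property).

Let $Y$ be a convex subcomplex, $\W(Y)$ the set of walls which cross it, and $\pi_Y$ the closest point projection onto $Y$, or gate map.
The walls separating $x$ from $\pi_Y(x)$ are those which separate $x$ from $Y$, and
$$d_Y(x,y):=d(\pi_Y(x),\pi_Y(y))=\#\big(\W(x,y)\cap\W(Y)\big).$$
The carrier $N(h)$ of a wall $h$ is convex, and is crossed exactly by $h$ and by the walls crossing $h$.

We order $\W(x,y)$ by setting $k<h$ if $k$ separates $x$ from $N(h)$.
Two distinct walls are incomparable if and only if they cross, so antichains have at most $D$ elements.
Geodesics from $x$ to $y$ correspond to total orders refining $<$.
If $k<h$ and no wall lies between them, then $N(k)$ meets $N(h)$.

\subsection{Flats}

Each $P\in\mc P$ acts cocompactly on some convex subcomplex $F_P$ \cite[Th.\,1.1]{SW}.
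Choose one for each $P$, and call their translates the \emph{flats}.
They form a locally finite family, and the stabiliser of $F_P$ is $P$.
Relative hyperbolicity enters through the following fact, which is explained in the appendix.

\begin{fact}\label{fact:grid}
There is an integer $\kappa\geq1$ with the following properties.
\begin{enumerate}
\item At most $\kappa$ walls cross two given distinct flats.
\item If $\W(x,z|z',y)$ and $\W(x,z'|z,y)$ both have more than $\kappa$ elements, then some flat is crossed by all but at most $\kappa$ walls of each of these two families.
\end{enumerate}
\end{fact}

A vertex $z\in I(x,y)$ is \emph{$\tau$-transient} if $\min(d_F(x,z),d_F(z,y))\leq\tau$ for every flat $F$.
As in \cite{Hru}, a vertex $z$ of a geodesic is a \emph{transition point} if the part of the geodesic within distance $10\kappa$ of $z$ is not contained in the $2\kappa$-neighborhood of a flat.

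\begin{lemma}\label{lem:flats}
Let $F$ be a flat.
\begin{enumerate}
\item\label{it:grid} If more than $2\kappa$ walls of $\W(x,z|z',y)$ cross $F$, then so do all but at most $\kappa$ walls of $\W(x,z'|z,y)$.
\item\label{it:near} If $z\in I(x,y)$ and both $d_F(x,z)$ and $d_F(z,y)$ exceed $2\kappa$, then $d(z,F)\leq2\kappa$. In particular, transition points are $12\kappa$-transient.
\item\label{it:overlap} A geodesic which stays within $2\kappa$ of two distinct flats has length at most $9\kappa$.
\item\label{it:trans} A subsegment of a geodesic which contains no transition point stays within $2\kappa$ of a single flat. A $\tau$-transient vertex of a geodesic is within $\tau+4\kappa+1$ of a transition point or of an endpoint.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first point, we may assume that the second family has more than $\kappa$ elements.
The flat given by Fact~\ref{fact:grid} shares more than $\kappa$ walls with $F$, so it is $F$.

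For the second point, a wall separating $z$ from $F$ has $x$ or $y$ on the side of $z$.
In the first case it lies in $\W(x,z|\pi_Fx,\pi_Fz)$.
The walls counted by $d_F(x,z)$ lie in $\W(x,\pi_Fx|z,\pi_Fz)$, so the first case concerns at most $\kappa$ walls.
The same holds for the second case.

If the endpoints of a geodesic are within $2\kappa$ of $F$, then all but at most $4\kappa$ of its walls cross $F$.
This gives the third point.
By the third point, the same flat can be used for two consecutive vertices which are not transition points.
The fourth point follows.
\end{proof}

\subsection{Finite-index subgroups}

Call a subgroup of $\G$ \emph{convex} if it acts cocompactly on a convex subcomplex of $X$.
Stabilisers of walls and of flats are convex, and so are their finite-index subgroups.

\begin{fact}\label{fact:sep}
A finite-index subgroup of $\G$ acts freely on $X$ with special quotient \cite[Th.\,1.2 and Cor.\,1.3]{OR}, \cite{GM}.
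Consequently, every product of finitely many convex subgroups is closed in the profinite topology of $\G$ \cite[Th.\,1.1]{She2}.
\end{fact}

The letter $\Delta$ always denotes a normal subgroup of finite index of $\G$.
A property holds for \emph{deep} $\Delta$ if it holds for all those contained in a suitable one.
We say $\Delta$ is \emph{$R$-faithful} if it acts freely, and if for any two distinct walls $h,k$ with $d(N(h),N(k))\leq R$, the orbits $\Delta h$ and $\Delta k$ are distinct, and a wall of $\Delta h$ crosses a wall of $\Delta k$ only if $h$ crosses $k$.

\begin{corollary}\label{cor:sep}
Let $\mc Z$ be a finite union of sets of walls of the form $H_1H_2\cdot k'$, with $H_1,H_2$ convex subgroups, and let $k\notin\mc Z$ be a wall.
Then $k\notin\Delta\mc Z$ for deep $\Delta$.
Moreover, for every $R$, deep subgroups are $R$-faithful.
\end{corollary}

\begin{proof}
If $k=\gamma k'$, then $\gamma$ is not in the closed set $H_1H_2\Stab(k')$, whence the first claim.
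Apply it to $\mc Z=\{h\}$, and to the set of walls crossing $h$, which is a finite union of $\Stab(h)$-orbits.
The second claim follows, since there are finitely many $\G$-orbits of pairs of walls at distance at most $R$.
\end{proof}

\section{A cubulation with walls between the flats}\label{sec:barriers}

In an arbitrary cubulation, a geodesic may go from one flat straight into another one, meeting only walls which cross one of the two.
This section remedies that.
The new walls play the role that closed quasi-Fuchsian surfaces play in cusped $3$-manifolds \cite{CF}, except that each of them only has to avoid the flats visited by a given geodesic.

\begin{proposition}\label{prop:barrier}
The cubulation $X$ and its flats can be chosen so that the following hold.
\begin{enumerate}
\item If a wall $h$ crosses a flat $F$, then $N(h)\cap F$ is unbounded.
\item For every $\tau$ there is $L$ with the following property. If $z\in I(x,y)$ is $\tau$-transient and at distance at least $L$ from $x$ and $y$, then there is $h\in\W(x,y)$ such that $N(h)\cap I(x,y)\subset B(z,L)$, and $\diam\pi_F(N(h))\leq L$ for every flat $F$ with $d_F(x,y)\geq L$.
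\end{enumerate}
\end{proposition}

\begin{proof}
Start with any cubulation $X_0$, with constants $\kappa$ and $D$, and set $\ell=50\kappa$.
The \emph{level} of a wall $k$ at a vertex $z$ is the largest $n$ for which there are walls $k_1,\dots,k_n=k$ such that each $k_i$ separates $z$ from $N(k_{i+1})$.
Walls of level at most $\ell$ have their carrier within $\ell D$ of $z$, so their number is uniformly bounded.
Fix a $2\ell D$-faithful subgroup $\Delta$.

\emph{The new walls.}
Let $z$ be a vertex, and let $\mc A,\mc A'$ be disjoint nonempty sets of walls of level $\ell$ at $z$, such that no wall of $\mc A$ crosses a wall of $\mc A'$.
There are finitely many $\G$-orbits of such triples.
No wall of $\Delta\mc A$ equals or crosses a wall of $\Delta\mc A'$.
Let $Y$ be the convex subcomplex spanned by the vertices which are not separated from $z$ by any wall of $\Delta(\mc A\cup\mc A')$.
Its $\Delta$-translates are equal or disjoint, so the subcomplexes $Y$ associated with all the triples form a locally finite family.

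Say that a wall \emph{bounds} $Y$ if it is dual to an edge leaving $Y$.
Such a wall belongs to $\Delta(\mc A\cup\mc A')$, and every vertex outside $Y$ lies beyond one of them.
The walls of $\mc A\cup\mc A'$ bound $Y$, because no wall of level less than $\ell$ is in $\Delta(\mc A\cup\mc A')$.
Two distinct bounding walls which have a vertex beyond both must cross.
Hence the vertices outside $Y$ split into two disjoint sets: the set $H$ of those beyond a bounding wall in $\Delta\mc A$, and the set $H'$ of those beyond a bounding wall in $\Delta\mc A'$.

No edge joins $H$ to $H'$.
Indeed it would be dual to a bounding wall in $\Delta\mc A$ and to one in $\Delta\mc A'$.
So every edge leaving $H$ ends in $Y$.
We call the partition of $X_0$ into $H$ and its complement a \emph{new wall}, with \emph{core} $Y$.

\emph{The new cubulation.}
Let $X$ be the CAT(0) cube complex dual to the old and new walls together \cite{Sag,Nic}.
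Its vertices are consistent choices of a side of each wall, and forgetting the new walls defines an equivariant surjection $q:X\to X_0$.
Suppose $q(x)$ is not in the core $Y$ of a new wall $w$.
An old half-space containing $q(x)$ and missing $Y$ is connected, so it lies on one side of $w$.
Thus $x$ chooses the side of $w$ which contains $q(x)$.
It follows that the fibers of $q$ are uniformly finite and that $X$ is locally finite.
So $X$ is a cubulation of $\G$ and $q$ is a quasi-isometry.
It also follows that $q(N(w))$ lies within distance $1$ of $Y$.

\emph{A wall near a transition point.}
Let $z$ be a transition point of a geodesic of $X_0$ from $x$ to $y$, at distance at least $\ell D$ from both ends.
Let $\mc X$ be the union of $\{x\}$ and of the flats $F$ with $d_F(x,z)>12\kappa$, and define $\mc Y$ similarly from $y$.
Let $\mc A$, resp.\ $\mc A'$, be the set of walls of level $\ell$ which separate $z$ from some point of $\mc X$, resp.\ $\mc Y$.
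We claim that $(z,\mc A,\mc A')$ is a triple as above.

Let $u\in\mc X$ and $v\in\mc Y$.
If $u$ lies in one of the flats $F$ defining $\mc X$, then some point of $I(x,z)$ is within $2\kappa$ of $F$ by Lemma~\ref{lem:flats}.\ref{it:near}.
So all but at most $2\kappa$ walls of $\W(z,u)$ lie in $\W(z,x)\cup\W(F)$.
The same holds for $v$, with $y$ and a flat $F'$.
As $z$ is $12\kappa$-transient, we have $F'\neq F$, and we obtain
$$\#\big(\W(z,u)\cap\W(z,v)\big)\leq29\kappa,\qquad \min(d_G(z,u),d_G(z,v))\leq15\kappa\ \text{ for every flat }G.$$
These bounds also hold if $u=x$ or $v=y$.
Suppose that two walls of level $\ell$, one in $\W(z,u)$ and one in $\W(z,v)$, are equal or cross, and let $z'$ be beyond both.
Then $\W(z,v|u,z')$ and $\W(z,u|v,z')$ have at least $\ell-29\kappa$ elements each.
Fact~\ref{fact:grid} gives a flat $G$ with $d_G(z,u),d_G(z,v)\geq20\kappa$, a contradiction.
This proves the claim.

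For the corresponding new wall we have $x\in H$ and $y\in H'$.
A wall which crosses the core $Y$ and separates $z$ from a point of $\mc X\cup\mc Y$ has level less than $\ell$.
Therefore the points of $I(x,y)$ within $1$ of $Y$ are uniformly close to $z$, and $\pi_F(Y)$ is uniformly bounded for every flat $F$ with $d_F(x,y)>24\kappa$.

\emph{Conclusion.}
Take as flats of $X$ the preimages under $q$ of the flats of $X_0$.
The quasi-isometry $q$ maps intervals into intervals and commutes with the gate maps onto flats.
So it maps transient points to transient points, which are close to transition points by Lemma~\ref{lem:flats}.\ref{it:trans}.
The second point of the proposition now follows from the previous step.
It remains true if the flats are replaced by others at bounded Hausdorff distance.

To get the first point, replace each flat $F$ by the intersection $F'$ of its cofinite half-spaces.
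Let us check that $F'$ is nonempty.
Finite half-spaces of $F$ are uniformly bounded, so a vertex $z\in F$ lies in finitely many of them.
The intersection $Z$ of their complements is cofinite and convex.
If $\pi_Z(z)$ were in a finite half-space, the corresponding wall would separate $z$ from $Z$, and $Z$ would be finite.
So $\pi_Z(z)\in F'$.
Now $F$ is within bounded distance of $F'$, so a wall crossing $F'$ has two infinite sides in $F'$.
Since $F'$ is one-ended, its carrier meets $F'$ in an unbounded set.
\end{proof}

From now on $X$ is given by Proposition~\ref{prop:barrier}, the constants $\kappa$ and $D$ are those of $X$, and $L$ is the constant associated with $\tau=12\kappa$.
A \emph{barrier} between $x$ and $y$ is a wall $h\in\W(x,y)$ such that $\diam(N(h)\cap I(x,y))\leq2L$, and $\diam\pi_F(N(h))\leq L$ whenever $d_F(x,y)\geq L$.
By the Helly property, two barriers crossed by a geodesic at distance more than $4L$ from each other are comparable.

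\section{How slowly can the coordinates of a flat be extended?}\label{sec:slow}

Until Section~\ref{sec:end} we assume the hypothesis of Theorem~\ref{thm:main}(a).
In this section we fix $P\in\mc P$ and its flat $F=F_P$.
In logarithmic coordinates, the action of $P$ on a simplex is a proper cocompact affine action on
$$E=\{t\in\R^{n+1}: t_0+\dots+t_n=0\},$$
where $n$ is the rank of $P$.
The linear part $\lambda(p)$ of $p\in P$ is a permutation of the coordinates.
We equip $E$ with the supremum norm.

\subsection{Coordinates on a flat}

A \emph{weight} is a function $\omega$ from oriented walls to $E$ which changes sign with the orientation.
Its \emph{primitive} is the function on $X$, defined up to a constant, obtained by summing $\omega$ along paths.
A \emph{row} is a bi-infinite sequence of nested walls crossing $F$.

\begin{lemma}\label{lem:coord}
There are a finite-index subgroup $P_*\subset P$, finitely many rows on each of which $P_*$ acts transitively by shifts, and a weight $\omega$ supported on these rows, with the following properties.
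The weight takes finitely many values, all in a lattice of $E$, and $\omega(ph)=\lambda(p)\omega(h)$ for $p\in P$.
Its primitive $b$ restricts to a quasi-isometry $F\to E$, and there is $C$ such that
$$\max_j\,(b_j(x)-b_j(y))\geq4\,d(x,y)-C\qquad\text{for all }x,y\in F.$$
\end{lemma}

\begin{proof}
Let $P_*=P\cap\Delta$, with $\Delta$ deep enough to be $0$-faithful and so that $P_*\subset\ker\lambda$.
Then $P_*$ identifies with a lattice of translations of $E$.
The walls in a $P_*$-orbit of $\W(F)$ do not cross, so they are the edges of a tree on which $P_*$ acts with one orbit of edges.
As $P_*$ is finitely generated and abelian, this tree is either bounded, or a line on which $P_*$ acts by translations.
The orbits of the second kind are our rows, and they define morphisms $\ell_1,\dots,\ell_m:P_*\to\Z$.

For a fixed $x\in F$ we have $d(x,px)\leq\sum_i|\ell_i(p)|+O(1)$, so $(\ell_1,\dots,\ell_m)$ is injective.
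Hence there are $\omega_1,\dots,\omega_m\in\Q P_*\subset E$ such that $p=\sum_i\ell_i(p)\omega_i$ for every $p\in P_*$.
Give weight $\omega_i$ to the walls of the $i$-th row, then average $h\mapsto\lambda(p)^{-1}\omega(ph)$ over $p\in P/P_*$.
The primitive still satisfies $b(px)=b(x)+p$ for $p\in P_*$, so it is a quasi-isometry on $F$.
Since $\max_jt_j\geq\|t\|/n$ on $E$, it remains to multiply $\omega$ by a large integer.
\end{proof}

\subsection{The extension}

We want to replace $b$ by a function which is equivariant under a finite-index subgroup of $\G$, and which is almost constant except along the translates of $F$ by this subgroup.

\begin{proposition}\label{prop:slow}
Let $T,\eps>0$, and let $\mc K$ be a finite union of $P$-orbits of walls $h$ such that $\pi_F(N(h))$ is bounded.
There are a finite-index subgroup $\G_P\subset\G$ containing $P$, and a map $\beta:X\to E$ equal to $b$ on $F$, such that:
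\begin{enumerate}
\item the differences $\beta(x)-\beta(y)$ lie in a lattice, and for each $\gamma\in\G_P$ there is a permutation $\lambda(\gamma)$ of the coordinates such that $\beta(\gamma x)-\lambda(\gamma)\beta(x)$ does not depend on $x$;
\item $\beta$ is bounded on $N(h)$ for every $h\in\mc K$;
\item there is $C$ such that $\|\beta(x)-\beta(y)\|\leq\eps\,d(x,y)+C$ whenever $d_{\gamma F}(x,y)\leq T$ for all $\gamma\in\G_P$.
\end{enumerate}
\end{proposition}

The first two points could be obtained from the canonical retraction of Haglund--Wise \cite{HW1} onto a neighborhood of $F$.
In Shepherd's description \cite{She1}, a walker moves in $X$, and an imitator confined to this neighborhood copies each step when it can.
To get the third point we use many imitators at once, and we count a step only when enough of them agree.
This device is inspired by the connected intersection theorems of \cite{HW2,She1}.

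\begin{proof}
\emph{Choice of constants.}
Choose $L'$ such that for every $h\in\mc K$ we have $d(N(h),F)\leq L'$, and at most $L'$ walls cross both $N(h)$ and $F$.
Set $r=2L'+2\kappa$.
Let $C_0\geq T$ be at least $2r+3$ times the number of rows, and let $R$ be an integer with $C_0\max\|\omega\|\leq\eps R$.
Fix an $R$-faithful subgroup $\Delta_0$ such that $P_0=P\cap\Delta_0$ is contained in $P_*$.

A \emph{class} is a $P_0$-orbit of walls in a row.
Two classes $\alpha,\alpha'$ are \emph{far} if $d(N(a),N(a'))>r$ for all $a\in\alpha$ and $a'\in\alpha'$.
In the row of $\alpha$, at most $2r+3$ classes are not far from $\alpha$.
So among more than $C_0$ classes, two are far.

Let $\mc Z(\alpha)$ be the set of walls whose carrier is within $R$ of $N(h)$, for some wall $h$ which either belongs to $\alpha$, or belongs to $\mc K$ and crosses a wall of $\alpha$.
We claim that if $\alpha,\alpha'$ are far and $k\in\mc Z(\alpha)\cap\mc Z(\alpha')$, then
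$$d(N(k),F)\leq R':=2R+2L'+\kappa.$$
Indeed, let $h,h'$ be the corresponding walls, whose carriers meet $N(a)$ and $N(a')$ for some $a\in\alpha$ and $a'\in\alpha'$.
More than $r$ walls separate $N(a)$ from $N(a')$.
They all cross $F$, so more than $2\kappa$ of them separate $N(h)$ from $N(h')$.
Choose $u,v\in N(h)$ with $d(u,F)\leq L'$ and $d(v,N(k))\leq R$, and choose $u',v'\in N(h')$ similarly.
All but at most $2R+2L'$ of the walls separating $F$ from $N(k)$ lie in $\W(u,u'|v,v')$.
The claim now follows from Lemma~\ref{lem:flats}.\ref{it:grid}.

Let $F^+$ be an iterated cubical neighborhood of $F$ which contains its $(R'+1)$-neighborhood.
It is convex and $P$-cocompact.
The walls dual to edges leaving $F^+$ form finitely many $P_0$-orbits.
None of them lies in $\W(F^+)$, or in $\mc Z(\alpha)\cap\mc Z(\alpha')$ for far classes.
By Corollary~\ref{cor:sep} there is $\Delta_1\subset\Delta_0$ such that, if one of these walls lies in $\Delta_1\mc Z$, where $\mc Z$ is $\W(F^+)$ or some $\mc Z(\alpha)$, then it lies in $\mc Z$.

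The \emph{label} of a wall, or of a dual edge, is its $\Delta_1$-orbit.
Let $\Theta_0$ be the set of labels of $\W(F^+)$, and $\Theta_\alpha$ the set of labels of $\W(F^+)\cup\mc Z(\alpha)$.
We have arranged that
\begin{equation}\label{eq:trap}
\text{no edge leaving $F^+$ has its label in $\Theta_0$, or in $\Theta_\alpha\cap\Theta_{\alpha'}$ for far $\alpha,\alpha'$.}
\end{equation}

\emph{The imitators.}
At a vertex $y$ there is at most one edge with a given label $t$.
Let $y\cdot t$ be its other endpoint, and set $y\cdot t=y$ if there is no such edge.
This is an involution of the set of vertices which commutes with $\Delta_1$.
Let $s,t$ be the labels of two crossing walls.
By faithfulness, an $s$-edge and a $t$-edge at a common vertex span a square.
So there is a $t$-edge at $y$ if and only if there is one at $y\cdot s$, in which case they are dual to the same oriented wall.
In particular the two involutions commute.

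Let $\Theta\supset\Theta_0$ be a set of labels and $x\in X$.
Read the labels along a path from a vertex $o\in F^+$ to $x$, erase those outside $\Theta$, and apply the remaining ones to $o$.
As $X$ is simply connected, the resulting vertex $y_\Theta(x)$ does not depend on the path.
It equals $x$ if $x\in F^+$, so it does not depend on $o$ either.
It also equals $x$ if $\Theta$ is the set of all labels.
By \eqref{eq:trap} we have $y_{\Theta_0}(x)\in F^+$.

The \emph{state} of $x$ is the family of orbits $(\Delta_1y_\Theta(x))_{\Theta\supset\Theta_0}$.
There are finitely many states, and the state at the end of an edge is determined by its label and by the state at its origin.
Hence an element $\gamma\in\Delta_1$ which preserves the state of one vertex preserves the state of every vertex, and these elements form a finite-index subgroup $\G_1$.
Let $\G_P=\langle\G_1,P\rangle$.

Say that $x$ is \emph{$\alpha$-synchronised} if
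$$\Delta_1y_\Theta(x)=\Delta_1y_{\Theta\cap\Theta_\alpha}(x)\qquad\text{for every }\Theta\supset\Theta_0.$$
This holds on $F^+$, and it is preserved when crossing an edge whose label is in $\Theta_\alpha$.

\emph{Definition of $\beta$.}
Consider an oriented edge from $x$ to $x'$.
Suppose that $y_{\Theta_0}$ maps it to an edge dual to an oriented wall $a$ in some class $\alpha$, and that $x$ is $\alpha$-synchronised.
Then we say that the edge is \emph{active}, of class $\alpha$, and we give it the value $\omega(a)$.
The other edges get the value $0$.

An active edge has the same label as $a$.
So all the walls within distance $R$ of its wall have their label in $\Theta_\alpha$.
It follows that the value changes sign with the orientation, and is the same on opposite sides of a square.
We have therefore defined a weight.
It is equal to $\omega$ on $F^+$, and we let $\beta$ be its primitive equal to $b$ on $F^+$.
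The value of an edge only depends on its label and on the state of its origin: indeed $\Delta_1$ preserves labels, so by \eqref{eq:trap} an element of $\Delta_1$ which sends a vertex of $F^+$ into $F^+$ preserves $F^+$, and hence lies in $P_0$.
So the weight is $\G_1$-invariant.
It is $P$-equivariant because the whole construction is.
This proves the first point.

Let $h\in\mc K$, and let $x$ move in $N(h)$, starting from $N(h)\cap F^+$.
By faithfulness, $y_{\Theta_0}(x)$ stays in $N(h)$.
Suppose it crosses a wall of a class $\alpha$.
Then $\Theta_\alpha$ contains the labels of all the edges of $N(h)$, so $x$ is $\alpha$-synchronised and the step is active.
Thus $\beta(x)=b(y_{\Theta_0}(x))$ on $N(h)$.
As finitely many walls of $\W(F)$ cross $N(h)$, this proves the second point.

For the third point, it suffices to show that a subsegment of length at most $R$ of a geodesic from $x$ to $y$ has at most $C_0$ active edges.
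Suppose it has more.
Their classes are distinct, since $\Delta_0$ is $R$-faithful, so two of them, $\alpha$ and $\alpha'$, are far.
All the labels of the subsegment lie in $\Theta_\alpha\cap\Theta_{\alpha'}$, so its first vertex $z$ is both $\alpha$- and $\alpha'$-synchronised.
For every $\Theta\supset\Theta_0$, we get
$$\Delta_1y_\Theta(z)=\Delta_1y_{\Theta\cap\Theta_\alpha\cap\Theta_{\alpha'}}(z)=\Delta_1y_{\Theta_0}(z),$$
where the last equality comes from \eqref{eq:trap}.
So $z$ has the same state as the vertex $y_{\Theta_0}(z)$ of $F^+$, and $z\in\gamma F^+$ for some $\gamma\in\G_1$.
By \eqref{eq:trap} again, the whole subsegment lies in $\gamma F^+$.
Its active edges are then dual to walls crossing $\gamma F$, so there are at most $T\leq C_0$ of them, a contradiction.
\end{proof}

\section{Construction of a representation with prescribed peripheral weights}\label{sec:rep}

\subsection{Colors}

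For a flat $F$, let $\mc K_F$ be the set of walls $h$ with $d(N(h),F)\leq L+2\kappa+1$ and $\diam\pi_F(N(h))\leq L$.
For each $P\in\mc P$, apply Proposition~\ref{prop:slow} with
$$\mc K=\mc K_{F_P},\qquad T=L+20\kappa,\qquad\eps=\tfrac1{2D}.$$
A \emph{color} is an element $c=\gamma\G_P$ of $\bigsqcup_P\G/\G_P$.
The flats of color $c$ are those of $\gamma\G_PF_P$, so each flat has exactly one color.
Choose a representative $\gamma$ and set $\beta_c=\beta\circ\gamma^{-1}$.
Denote the coordinates of $\beta_c$ by $(\beta_i)_{i\in J_c}$, and let $J=\bigsqcup_cJ_c$.
The group $\G$ acts on the finite set $J$, in such a way that $\beta_{\gamma i}(\gamma x)-\beta_i(x)$ does not depend on $x$.
For $i\in J_c$ we have
\begin{equation}\label{eq:slow}
|\beta_i(x)-\beta_i(y)|\leq\tfrac1{2D}d(x,y)+C\quad\text{if $d_F(x,y)\leq T$ for all flats $F$ of color $c$.}
\end{equation}

A wall $h$ is \emph{coupled} to $c$ if $\beta_c$ is bounded on $N(h)$.
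If $F$ has color $c$, then the walls of $\mc K_F$ are coupled to $c$, while those which cross $F$ are not, by Proposition~\ref{prop:barrier}.
Let $J(h)$ be the union of the sets $J_c$ over the colors coupled to $h$.
For $i\in J(h)$, let $\beta_i(h)$ be the maximum of $\beta_i$ on $N(h)$.
As there are finitely many orbits of walls, $\beta_i-\beta_i(h)$ is uniformly bounded on $N(h)$.

Let $U=\R^J$, with basis $(e_i)$.
Given $\eta>0$, we attach to each vertex $x$ and each wall $h$ the vectors and linear forms
$$u_x=\sum_{i\in J}e^{\beta_i(x)}e_i,\quad\varphi_x=\sum_{i\in J}e^{-\beta_i(x)}e_i^*,\quad u_h=\eta\!\sum_{i\in J(h)}\!e^{\beta_i(h)}e_i,\quad\varphi_h=\eta\!\sum_{i\in J(h)}\!e^{-\beta_i(h)}e_i^*.$$
They are equivariant for the action $\gamma e_i=e^{\beta_{\gamma i}(\gamma x)-\beta_i(x)}e_{\gamma i}$ of $\G$ on $U$, which has determinant $\pm1$.
Set $g(h,k)=\varphi_h(u_k)\geq0$.
We fix $\eta$ so small that:
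\begin{itemize}
\item $g(h,k)\leq1$ if $h$ and $k$ are equal or cross;
\item $g(h_i,h_j)\leq2^{|i-j|}$ if $h_1,h_2,\dots$ are the successive walls of a geodesic contained in a flat.
\end{itemize}
The second condition can be met because these walls are not coupled to the color of the flat, and \eqref{eq:slow} applies to all the other colors.

\subsection{The reflections}

Reflections attached to crossing walls must commute, so we correct $g$ by a function which factors through a finite quotient.
If $\gamma$ acts trivially on $J$, then $\beta_c(\gamma x)-\beta_c(x)$ is a vector $r_c(\gamma)$ with zero coordinate sum, and $r_c$ is a morphism to a lattice.
For deep $\Delta$, the nonzero values of $r_c$ on $\Delta$ are therefore as large as we like.
So we can fix a $0$-faithful subgroup $\Delta$, acting trivially on $J$, such that
\begin{equation}\label{eq:jump}
g(h,\gamma k)=g(h,k)\quad\text{or}\quad g(h,\gamma k)\geq6\qquad\text{if $\gamma\in\Delta$ and $h,k$ are equal or cross.}
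\end{equation}
Let $S$ be the finite set of $\Delta$-orbits $[h]$ of walls.
Define $\mu:S\times S\to[-2,4]$ by
$$\mu([h],[h])=-1-g(h,h),\qquad\mu([h],[k])=-g(h,k)\ \text{ if $h$ crosses $k$,}$$
and by $\mu=4$ on the remaining pairs.
This is well defined by \eqref{eq:jump}, and $\G$-invariant.
Set $m(h,k)=g(h,k)+\mu([h],[k])$.
From \eqref{eq:jump} and faithfulness we get:
\begin{itemize}
\item $m(h,h)=-1$, and $m(h,k)=0$ if $h$ crosses $k$;
\item $m(h,k)\geq0$ if $[h]\neq[k]$, and $m(h,k)\geq\max(-1,\,g(h,k)-2)$ in all cases;
\item $m(h,k)\geq4$ and $[h]\neq[k]$ if $h,k$ are distinct, do not cross, and $N(h)$ meets $N(k)$.
\end{itemize}

Let $V=U\oplus\R^S\oplus\R\oplus\R^{\G/\Delta}$, and let $\rho_0$ be the natural action of $\G$ on $V$.
The last summand only serves to make the final representation faithful.
Consider the equivariant families of vectors and linear forms
\begin{align*}
a_h&=(u_h,e_{[h]},0,0),& p_h&=\Big(\varphi_h,\ \textstyle\sum_s\mu([h],s)e_s^*,\ 1,\ 0\Big),\\
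a_x&=(u_x,0,1,0),& p_x&=\Big(\varphi_x,\ \textstyle\sum_se_s^*,\ 1,\ 0\Big).
\end{align*}
Let $\|\cdot\|_x$ be the $\ell^1$-norm on $V$ in which the coordinate $i\in J$ has weight $e^{-\beta_i(x)}$ and the others have weight $1$.

We have $p_h(a_k)=m(h,k)$.
So $\sigma_h(v)=v+2p_h(v)a_h$ is a reflection, and $\sigma_h$ commutes with $\sigma_k$ if $h$ crosses $k$.
If a path from $x$ to $y$ crosses $h_1,\dots,h_n$, then
$$f(y,x)=\sigma_{h_n}\cdots\sigma_{h_1}$$
only depends on $x$ and $y$.
Fix a base vertex $o$.
Since $f(\gamma y,\gamma x)=\rho_0(\gamma)f(y,x)\rho_0(\gamma)^{-1}$, the formula
$$\rho(\gamma)=f(o,\gamma o)\,\rho_0(\gamma)$$
defines a representation of $\G$ on $V$, with determinant $\pm1$.
We study it through the $\G$-invariant function
$$K(y,x)=p_y\big(f(y,x)a_x\big).$$
From now on, $A\lesssim B$ means $A\leq CB$ for a constant $C$ which only depends on the choices made so far.

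\subsection{Positivity}

We will need to perform some of the reflections only partially.
Let $x,y$ be vertices.
A \emph{run} from $x$ to $y$ consists of an initial vector $v_0$ with $\|v_0-a_x\|_x\leq\tfrac1{10}$ and of numbers $\theta_h\in[1,2]$, for $h\in\W(x,y)$.
Its \emph{increments} $t_h$ and its \emph{values} $v(z)$, for $z\in I(x,y)$, are defined by
$$t_h=p_h(v_0)+\sum_{k<h}\theta_k\,m(h,k)\,t_k,\qquad v(z)=v_0+\sum_{k\in\W(x,z)}\theta_kt_ka_k.$$
When a geodesic from $x$ to $y$ crosses $h$, the value changes from $v$ to $v+\theta_hp_h(v)a_h$, because $m$ vanishes on crossing pairs.
So if all the $\theta_h$ equal $2$, then $v(z)=f(z,x)v_0$.
We write $m^+=\max(m,0)$.

\begin{lemma}\label{lem:pos}
Every run satisfies $\|v(z)\|_z\leq2p_z(v(z))$ and
\begin{equation}\label{eq:pos}
t_h\geq\tfrac12p_h(a_x)+\tfrac12\sum_{k<h}m^+(h,k)\,t_k.
\end{equation}
In particular $t_h\geq\tfrac12$, and $t_h\geq2t_k$ if $k<h$.
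\end{lemma}

\begin{proof}
The last sentence follows from \eqref{eq:pos}, since $p_h(a_x)\geq1$, and $m(h,k)\geq4$ when $k$ is maximal below $h$.
We prove \eqref{eq:pos} by induction on $h$.
As $|\mu|\leq4$, we have $p_h(v_0)\geq\tfrac12p_h(a_x)$.
Negative terms in the definition of $t_h$ can only come from the walls $k<h$ with $[k]=[h]$.
These do not cross, so they form a chain.
If this chain is nonempty, its largest element $k$ is not maximal below $h$, so $k<k'$ for some $k'$ which is.
By induction, the sum of the increments over the chain is at most $2t_k\leq t_{k'}$.
The negative terms therefore add up to at least $-2t_{k'}\geq-\tfrac12m(h,k')t_{k'}$, which gives \eqref{eq:pos}.

It follows that the coordinates of $v(z)$ in $U$ are positive, and contribute equally to $\|v(z)\|_z$ and to $p_z(v(z))$.
The other coordinates contribute at most $\tfrac{11}{10}+\sum\theta_kt_k$ to the first quantity and at least $\tfrac9{10}+\sum\theta_kt_k$ to the second.
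\end{proof}

Applying the lemma to the initial vectors $a_x\pm v$ and $a_x$, we obtain
\begin{equation}\label{eq:norm}
\|f(y,x)v\|_y\leq20\,K(y,x)\|v\|_x,\qquad\|f(y,x)a_x\|_y=K(y,x)\geq2^{d(x,y)/D}.
\end{equation}
For the last inequality, use a chain of length at least $d(x,y)/D$ in $\W(x,y)$.
In particular $K(y,x)\leq20K(y,z)K(z,x)$ for all $x,y,z$.
So moving $x$ or $y$ by a bounded distance changes $K(y,x)$ by a bounded factor.

\subsection{The action along a flat}

Let $U_c=\R^{J_c}$, and let $V_c'\subset V$ be the span of the other basis vectors.

\begin{lemma}\label{lem:flat action}
Let $x,y$ lie in a flat of color $c$.
Then $f(y,x)$ is the identity on $U_c$, it preserves $V'_c$, and
$$K(y,x)\gtrsim e^{4d(x,y)},\qquad\|f(y,x)v\|_y\lesssim22^{d(x,y)}\|v\|_x\ \text{ for }v\in V'_c.$$
\end{lemma}

Note that $e^4>22$, so the weights of $U_c$ dominate all the others.

\begin{proof}
The walls $h_1,\dots,h_n$ of a geodesic from $x$ to $y$ are not coupled to $c$.
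So $a_{h_i}\in V_c'$ and $p_{h_i}$ vanishes on $U_c$, whence the first assertions.
The lower bound follows from $K(y,x)\geq\varphi_y(u_x)$ and Lemma~\ref{lem:coord}.

Let $v\in V_c'$ with $\|v\|_x\leq1$.
We have $f(y,x)v=v+2\sum_it_ia_{h_i}$, where
$$t_i=p_{h_i}(v)+2\sum_{j<i}m(h_i,h_j)t_j.$$
By \eqref{eq:slow} for the colors other than $c$, we have $|p_{h_i}(v)|\lesssim2^i$, $\|a_{h_i}\|_y\lesssim2^{n-i}$ and $\|v\|_y\lesssim2^n$.
By the choice of $\eta$, we have $|m(h_i,h_j)|\leq5\cdot2^{i-j}$.
Hence $s_i=2^{-i}|t_i|$ satisfies $s_i\leq C+10\sum_{j<i}s_j$, so that $s_i\lesssim11^i$.
This gives the upper bound.
\end{proof}

\section{Estimates across a barrier}\label{sec:estimates}

The goal of this section is to show that a definite proportion of any run goes through each barrier.

Besides runs, we use the \emph{dual run} from $y$ to $x$, whose value at $z$ is the linear form $p_y\circ f(y,z)$.
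Its increments are
$$t_h^*=p_y(a_h)+2\sum_{k>h}m(k,h)\,t_k^*.$$
It is obtained by exchanging the roles of vectors and linear forms, which transposes $m$ and replaces $\beta_i$ with $-\beta_i$.
The proof of \eqref{eq:pos} applies to it without change.

\subsection{The main lemma}

\begin{lemma}\label{lem:main}
Let $h$ be a barrier between $x$ and $y$, and let $z=\pi_{N(h)}(x)$.
Every run from $x$ to $y$ satisfies $\|v(z)\|_z\lesssim t_h$.
Moreover $p_y\circ f(y,z)$ has norm $\lesssim t_h^*$ with respect to $\|\cdot\|_z$.
\end{lemma}

\begin{proof}
The walls of $\W(x,z)$ are those below $h$.
For $k\leq h$, let $\delta(k)$ be the largest number of steps of an increasing chain from $k$ to $h$.
At most $D$ walls have a given value of $\delta$, and $t_k\leq2^{-\delta(k)}t_h$ by Lemma~\ref{lem:pos}.
Thus
\begin{equation}\label{eq:sum}
\sum_{k<h}t_k\leq D\,t_h,
\end{equation}
and this holds for any wall in place of $h$.
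It bounds the coordinates of $v(z)$ outside $U$.
It remains to prove, for each color $c$ and each $i\in J_c$, that
\begin{equation}\label{eq:goal}
e^{\beta_i(x)-\beta_i(z)}+\sum_kt_k\,e^{\beta_i(k)-\beta_i(z)}\lesssim t_h,
\end{equation}
where the sum is over the walls $k<h$ coupled to $c$.

Choose a geodesic from $x$ to $y$ which first crosses the walls $k\leq h$ by decreasing values of $\delta$.
Let $x_k$ be the vertex just before $k$, so that $x_h=z$ and $d(x_k,z)\leq D\delta(k)$.
Among the barriers $k\leq h$ which are coupled to $c$, let $h'$ be the last one crossed, and set $x'=x_{h'}$.
If there is no such barrier, set $x'=x$.

We claim that $d_F(x',z)\leq T$ for every flat $F$ of color $c$.
Suppose not.
By Lemma~\ref{lem:flats}.\ref{it:near}, a subsegment of length at least $10\kappa$ between $x'$ and $z$ stays within $2\kappa$ of $F$, and ends more than $L+1$ after $x'$.
Extend it forward along the geodesic as long as it stays within $2\kappa$ of $F$, and let $w$ be its last vertex.
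If $w$ is past $z$, or within $L+1$ of $z$, then $h\in\mc K_F$.
So $h'=h$ and $x'=z$, which is absurd.
Otherwise $w$ is a transition point, by Lemma~\ref{lem:flats}.\ref{it:overlap}.
Proposition~\ref{prop:barrier} gives a barrier which is crossed within $L$ of $w$.
It belongs to $\mc K_F$ and is crossed before $z$, which contradicts the choice of $x'$.

By the claim and \eqref{eq:slow}, if $k$ is coupled to $c$ and is crossed between $x'$ and $z$, then
\begin{equation}\label{eq:term}
t_k\,e^{\beta_i(k)-\beta_i(z)}\lesssim\big(\tfrac{\sqrt e}2\big)^{\delta(k)}t_h.
\end{equation}
The sum of these terms is $\lesssim t_h$.
If $h'$ does not exist, this accounts for the whole sum in \eqref{eq:goal}, and the first term is $\lesssim e^{d(x,z)/2D}\leq2^{d(x,z)/D}\leq2t_h$.

Suppose that $h'$ exists.
Note that \eqref{eq:term} holds for $k=h'$, even if $h'=h$.
It also holds for a coupled wall $k$ which comes before $h'$ and crosses it, because then $\beta_i(k)-\beta_i(h')$ is bounded and $\delta(k)\geq\delta(h')$.
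We are left with the first term and the walls $k<h'$.
Apply \eqref{eq:pos} and \eqref{eq:sum} to $h'$, and use $m\geq g-2$, to get
$$\varphi_{h'}(u_x)+\sum_{k<h'}g(h',k)\,t_k\lesssim t_{h'}.$$
Keeping only the index $i\in J(h')$ in the left-hand side, we see that the remaining terms of \eqref{eq:goal} add up to $\lesssim t_{h'}e^{\beta_i(h')-\beta_i(z)}\lesssim t_h$.
This proves the first assertion.

The same argument, applied to the dual run, bounds the norm of $p_y\circ f(y,z')$ with respect to $\|\cdot\|_{z'}$, where $z'=\pi_{N(h)}(y)$.
Since $z,z'\in N(h)\cap I(x,y)$, we have $d(z,z')\leq2L$, and the second assertion follows.
\end{proof}

\subsection{Multiplicativity and contraction}

Call $p_y(v(y))$ the \emph{mass} of a run from $x$ to $y$.
It is positive by Lemma~\ref{lem:pos}.
Let $h$ be a barrier, and suppose that $\theta_k=2$ for all the walls $k$ which are not below $h$.
Then $v(y)=f(y,z)v(z)$ for $z=\pi_{N(h)}(x)$, so Lemma~\ref{lem:main} gives
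\begin{equation}\label{eq:mass}
p_y(v(y))\lesssim t_h\,t_h^*.
\end{equation}
For $0\leq s\leq t_h$, we may lower $\theta_h$ so as to subtract $sa_h$ from the value just after $h$.
This produces another run, whose mass is smaller by $s\,t_h^*$.

\begin{proposition}\label{prop:mult}
For every $\tau$ there is $C_\tau$ such that, if $z\in I(x,y)$ is $\tau$-transient, then
$$K(y,z)\,K(z,x)\leq C_\tau\,K(y,x).$$
\end{proposition}

\begin{proof}
This is clear if $z$ is at bounded distance from $x$ or $y$.
Otherwise, by Lemma~\ref{lem:flats}.\ref{it:trans} and Proposition~\ref{prop:barrier}, we may move $z$ by a bounded distance and assume that $z=\pi_{N(h)}(x)$ for a barrier $h$.
Take the run with $v_0=a_x$ and all $\theta_k=2$, whose mass is $K(y,x)$.
Subtracting $t_ha_h$ leaves a positive mass, so $K(y,x)\geq t_ht_h^*$.
By Lemma~\ref{lem:main} we have $K(z,x)\lesssim t_h$ and $K(y,z)\lesssim t_h^*$.
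\end{proof}

The next proof is Doeblin's coupling argument from the theory of Markov chains.

\begin{proposition}\label{prop:rank}
There is $\vartheta<1$ such that, if there are barriers $h_1<\dots<h_n$ between $x$ and $y$, then $f(y,x):(V,\|\cdot\|_x)\to(V,\|\cdot\|_y)$ is at distance $\lesssim\vartheta^nK(y,x)$ from an operator of rank one.
\end{proposition}

\begin{proof}
Write $f=f(y,x)$ and $K=K(y,x)$, and let $\|v\|_x\leq\tfrac1{10}$.
All the above estimates on masses are homogeneous, so they apply to positive multiples of runs.
Consider the two runs with all $\theta_k=2$ and initial vectors $a_x+v$ and $(1+p_y(fv)/K)\,a_x$.
They have the same mass, which is $\lesssim K$.
The difference of their final values is
$$fv-K^{-1}p_y(fv)\,fa_x.$$

For $h=h_1,\dots,h_n$ in turn, subtract $sa_h$ from both runs, where $s$ is the smaller of their two increments at $h$.
This does not change the difference of the final values.
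The two masses remain equal, and by \eqref{eq:mass} they are multiplied at each step by at most some fixed $\vartheta<1$.
In the end both final values have norm $\lesssim\vartheta^nK$ by Lemma~\ref{lem:pos}, and so does their difference.
\end{proof}

\section{The convex core is compact}\label{sec:core}

\subsection{The invariant domain}

Set
$$v_x=f(o,x)a_x,\qquad v_x^*=p_x\circ f(x,o),\qquad|v|_x=\|f(x,o)v\|_x.$$
These vectors, linear forms and norms are $\rho$-equivariant.
We have $v_y^*(v_x)=|v_x|_y=K(y,x)$ and $|v|_y\leq20K(y,x)|v|_x$.

Let $\tO$ be the interior of the closed convex cone
$$\{v\in V:\ |v|_x\leq2v_x^*(v)\text{ for every vertex }x\},$$
which contains no line.
By Lemma~\ref{lem:pos}, all the $v_x$ lie in $\tO$.
So $\O=\PP(\tO)$ is a $\rho(\G)$-invariant properly convex open set.
Let $\mc H$ be the closed convex cone spanned by the $v_x$.
For $v\in\mc H$, the vector $f(x,o)v$ has nonnegative coordinates, and none in the last summand, so $|v|_x=v_x^*(v)$.

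A \emph{limit vector} is a limit of $v_{x_n}/K(o,x_n)$ for a sequence $x_n\to\infty$.
By Carath\'eodory's theorem, every element of $\mc H$ is a finite nonnegative combination of vectors $v_x$ and of limit vectors.

\subsection{Two kinds of limits}

Let $F$ be a flat of color $c$, and let $x\in F$.
By Lemma~\ref{lem:flat action}, the image under $f(o,x)$ of the splitting $U_c\oplus V_c'$ and of the basis of $U_c$ does not depend on $x$.
We denote this splitting by $U_F\oplus V_F'$.
We call \emph{$F$-coordinates} of a vector the coordinates of its component in $U_F$, and we denote by $\Sigma_F\subset U_F$ the nonnegative orthant.

\begin{lemma}\label{lem:limit flat}
Let $F$ be a flat and $x_n\to\infty$.
\begin{enumerate}
\item Suppose $d_F(o,x_n)\to\infty$. If $|u_n|_{x_n}$ is bounded, then the accumulation points of $u_n/K(o,x_n)$ lie in $U_F$. The accumulation points of $v_{x_n}^*/K(x_n,o)$ vanish on $V'_F$.
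\item The cone $\Sigma_F$ is contained in $\mc H$, and is the intersection of $U_F$ with the closure of $\tO$.
\item Suppose $d_F(o,x_n)$ is bounded. Then the $F$-coordinates of a limit of $v_{x_n}/K(o,x_n)$ are all positive.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, constants may depend on $F$.
Let $z_n=\pi_F(x_n)$.
For any $y\in F$, the vertex $z_n$ lies in $I(x_n,y)$ and is $\kappa$-transient.
Proposition~\ref{prop:mult} gives
\begin{equation}\label{eq:gate}
K(y,x_n)\gtrsim K(y,z_n)K(z_n,x_n),\qquad K(x_n,y)\gtrsim K(x_n,z_n)K(z_n,y).
\end{equation}
In the first point, $u_n/K(o,x_n)$ therefore has norm $\lesssim1/K(o,z_n)$ for $|\cdot|_{z_n}$.
By Lemma~\ref{lem:flat action}, its component in $V'_F$ has norm $\lesssim(22/e^4)^{d(o,z_n)}$ for $|\cdot|_o$, which tends to $0$.
Similarly, for $v\in V_F'$ we have $|v|_{x_n}/K(x_n,o)\lesssim|v|_{z_n}/K(z_n,o)\to0$.

For $y\in F$, the $F$-coordinates of $v_y$ are the numbers $e^{\beta_i(y)}$, and $v_y^*$ takes the values $e^{-\beta_i(y)}$ on the basis of $U_F$.
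Recall that $\beta_c$ is a quasi-isometry on $F$.
Let $\beta_c(y)$ go to infinity near a ray along which the coordinate $i$ is strictly the largest.
By the first point, $v_y/K(o,y)$ tends to a positive multiple of the $i$-th basis vector of $U_F$.
Along the opposite ray, $v_y^*/K(y,o)$ tends to a positive multiple of the $i$-th $F$-coordinate.
This proves the second point.

In the third point we may assume that $z_n$ is constant.
If $\xi$ is the limit, then \eqref{eq:gate} bounds $v_y^*(\xi)/K(y,o)$ from below, uniformly in $y\in F$.
We conclude by letting $y$ go to infinity as above.
\end{proof}

\begin{lemma}\label{lem:limit line}
Suppose that $z_n\to\infty$ and that $d_F(o,z_n)$ is bounded for each flat $F$.
After passing to a subsequence, there is a line $\mc L\subset V$ with the following properties.
\begin{enumerate}
\item If $z_n\in I(o,x_n)$ and $|u_n|_{x_n}$ is bounded, then the accumulation points of $u_n/K(o,x_n)$ lie in $\mc L$.
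\item Every $v\in\mc L$ satisfies $\inf_x|v|_x=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that geodesics from $o$ to $z_n$ converge to a ray.
This ray does not end in the $2\kappa$-neighborhood of a flat.
By Lemma~\ref{lem:flats}.\ref{it:trans} it has transition points $y_k\to\infty$.
Let
$$\mc L=\Big\{v\in V:\ \sup_kK(o,y_k)\,|v|_{y_k}<\infty\Big\}.$$
This is a linear subspace, and it satisfies the second point by \eqref{eq:norm}.
For fixed $k$ and large $n$, the vertex $y_k$ is a transition point of a geodesic from $o$ to $x_n$.
So $K(o,x_n)\gtrsim K(o,y_k)K(y_k,x_n)$ by Proposition~\ref{prop:mult}, which gives the first point.
In particular $\mc L$ contains a limit vector, so it is nonzero.

By Proposition~\ref{prop:barrier}, there are arbitrarily long chains of barriers between $y_k$ and $o$ when $k$ is large.
By Proposition~\ref{prop:rank}, there are hyperplanes on which $|v|_o\leq\eps_kK(o,y_k)|v|_{y_k}$, with $\eps_k\to0$.
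For large $k$ they meet $\mc L$ only at $0$, so $\mc L$ is a line.
\end{proof}

\begin{proposition}\label{prop:boundary}
If $v\in\mc H$ is not in $\tO$, then $\inf_x|v|_x=0$.
\end{proposition}

\begin{proof}
We may assume $v\neq0$.
If $|v|_w/K(w,o)$ were bounded below, then every small enough vector $u$ would satisfy $|u|_w\leq\tfrac14|v|_w$ for all $w$, and $v$ would be in $\tO$.
So there is a sequence $w_n\to\infty$ such that $v^*_{w_n}/K(w_n,o)$ converges to a linear form $\psi$ with $\psi(v)=0$.
This form is nonnegative on $\mc H$ and positive on each $v_x$.
Hence $v$ is a nonnegative combination of finitely many limit vectors in $\ker\psi$.
Let $\xi=\lim v_{x_n}/K(o,x_n)$ be one of them.
After extraction, there are two cases.

Suppose first that $d_F(o,w_n)\to\infty$ for some flat $F$, of color $c$.
By Lemma~\ref{lem:limit flat}, the form $\psi$ is a nonzero nonnegative combination of the $F$-coordinates.
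The same lemma shows that $d_F(o,x_n)\to\infty$, and then that $\xi\in\Sigma_F$.
So $v\in\Sigma_F$, and one of its $F$-coordinates $(v_i)_{i\in J_c}$ vanishes, say $v_j$.
Let $y$ go to infinity in $F$ so that $\beta_i(y)\to+\infty$ for all $i\in J_c\smallsetminus\{j\}$.
Then $|v|_y=\sum_iv_ie^{-\beta_i(y)}$ tends to $0$.

Suppose now that $d_F(o,w_n)$ is bounded for each $F$.
We may assume that $v_{w_n}/K(o,w_n)$ converges to a limit vector $\zeta$.
Let $z_n$ be the median of $o,x_n,w_n$.
Assume that $z_n$ takes a constant value $z$ along a subsequence.
Only finitely many flats are within $2\kappa$ of $z$.
So by Lemma~\ref{lem:flats}.\ref{it:near}, the vertex $z\in I(x_n,w_n)$ is $\tau$-transient for some $\tau$ independent of $n$.
Proposition~\ref{prop:mult} then yields
$$\psi(\xi)=\lim\frac{K(w_n,x_n)}{K(w_n,o)K(o,x_n)}>0,$$
a contradiction.
Thus $z_n\to\infty$.
As $z_n$ lies in $I(o,x_n)$ and in $I(o,w_n)$, Lemma~\ref{lem:limit line} shows that $\xi$ is proportional to $\zeta$ and that $\inf_x|\zeta|_x=0$.
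So $v$ is proportional to $\zeta$, which concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and of Corollary~\ref{cor:3mfd}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with (a).
We have $|\rho(\gamma)v_o|_o=K(o,\gamma o)$, which tends to infinity with $\gamma$, and $\det\rho(\gamma)=\pm1$.
So the induced morphism $\G\to\PGL(V)$ has discrete image and finite kernel.
The action on $\R^{\G/\Delta}$ shows that this kernel lies in the torsion-free group $\Delta$, so it is trivial.

Let $\mc C=\PP(\mc H)\cap\O$, a closed invariant convex subset of $\O$.
We claim that $\mc C/\G$ is compact.
For a vertex $z$, consider the compact set
$$\mc D_z=\PP\{v\in\mc H:\ |v|_z\leq|v|_x\text{ for every vertex }x\}.$$
It is contained in $\O$ by Proposition~\ref{prop:boundary}.
If $v\in\mc H\cap\tO$, then $v-\eps v_o\in\tO$ for some $\eps>0$.
So $|v|_x\geq\eps K(x,o)$, which tends to infinity with $x$, and $[v]$ lies in some $\mc D_z$.
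As $X$ has finitely many orbits of vertices, the claim follows.

Next we show that the full orbital limit set $\Lambda$ is $\PP(\mc H)\cap\partial\O$.
Let $u\in\tO$ and $\gamma_n\to\infty$, and set $x_n=\gamma_no$ and $u_n=\rho(\gamma_n)u$.
Then $|u_n|_{x_n}$ is constant, and $|u_n|_o/K(o,x_n)$ is bounded above and below.
After extraction, $u_n/K(o,x_n)$ converges to a nonzero vector $\xi$ in the closure of $\tO$, and one of Lemmas~\ref{lem:limit flat} and \ref{lem:limit line} applies to $(x_n)$.
In the first case $\xi$ lies in some $\Sigma_F$.
In the second case it is proportional to a limit vector.
So $\Lambda\subset\PP(\mc H)$.
Conversely, by cocompactness a point of $\PP(\mc H)\cap\partial\O$ is a limit of points $\gamma_nq_n$, with $q_n\to q\in\mc C$.
The Hilbert distance between $\gamma_nq_n$ and $\gamma_nq$ tends to $0$, so this point is also the limit of $\gamma_nq$.

Thus $\Lambda$ is compact, and its convex hull in $\O$ is a closed subset of $\mc C$.
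It remains to see that this convex hull is nonempty.
Take longer and longer segments in $\mc C$, and translate their midpoints into a fixed compact set.
They accumulate on a line of $\mc C$ with both endpoints in $\Lambda$.
This proves (a).

For (b), each $P\in\mc P$ has a free abelian subgroup of finite index, which is closed in the profinite topology by Fact~\ref{fact:sep}.
So a deep subgroup of $\G$ is cubulated and hyperbolic relative to abelian subgroups, and (a) applies to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3mfd}]
In the first point, $\pi_1(M)$ is hyperbolic relative to its cusp subgroups, which are isomorphic to $\Z^2$, and it is cubulated \cite{CF}.
So Theorem~\ref{thm:main}(a) applies.

In the second point, the condition on $M$ is invariant under finite covers, so its necessity is the result of \cite{IZ2} recalled in the introduction.
If $M$ is modelled on $\R^3$, $\Hb^2\times\R$ or $\Hb^3$, then a finite cover of $M$ is a quotient of a tetrahedron, of a cone over a disc, or of an ellipsoid.
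Otherwise, after passing to a finite cover, $M$ is glued from cusped hyperbolic manifolds along tori.
Its fundamental group is hyperbolic relative to the groups of these tori \cite{Dah}.
It is virtually cubulated by Tidmore's theorem \cite{Tid}, whose only condition bears on Seifert pieces.
So Theorem~\ref{thm:main} applies to a finite-index subgroup.
\end{proof}

\appendix

\section{Grids of walls}

We deduce Fact~\ref{fact:grid} from two standard properties of a geodesic space on which a relatively hyperbolic group acts properly and cocompactly, applied to the $1$-skeleton of $X$.
The first is that the closest point projection of a peripheral set onto another one has uniformly bounded diameter \cite{Sis}.
Since $X$ is uniformly locally finite, this gives the first point.

The second is that triangles are relatively thin \cite[\S8]{DS}, \cite[\S4]{SW}.
There is an integer $\delta$ such that, for every geodesic triangle, the points of a side which are not within $\delta$ of the two other sides all lie within $\delta$ of one flat.

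\begin{proof}[Proof of the second point of Fact~\ref{fact:grid}]
Let $\mc A=\W(x,z|z',y)$ and $\mc B=\W(x,z'|z,y)$ have more than $3\delta+1$ elements.
Replacing $z$ and $z'$ with their gates on $I(x,y)$ does not change these sets.
Consider a triangle with vertices $x,z',y$ whose side from $x$ to $y$ passes through $z$.
This side crosses $\mc B$ before $z$ and $\mc A$ after $z$.

Let $u$ be a vertex of this side at which exactly $\delta+1$ walls of $\mc B$ have been crossed.
Let $u'$ be one at which exactly $\delta+1$ walls of $\mc A$ remain to be crossed.
Each of $u,u'$ is separated from the side $[x,z']$ by more than $\delta$ walls of $\mc B$, and from the side $[z',y]$ by more than $\delta$ walls of $\mc A$.
So both lie within $\delta$ of the same flat, and all but at most $2\delta$ walls of $\W(u,u')$ cross this flat.
Hence any $\kappa\geq3\delta+1$ works.
\end{proof}

\end{document}
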